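\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\kk}{\mathbf k}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\pp}{\mathsf p}
\newcommand{\qq}{\mathsf q}
\newcommand{\eps}{\varepsilon}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Spin}{\mathrm{Spin}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
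\DeclareMathOperator{\Ret}{Ret}

\title[Compact $p$-adic quotients in higher corank]{Compact quotients of $p$-adic homogeneous spaces of higher corank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be an absolutely simple group over a $p$-adic field and $H$ a noncompact reductive subgroup with $\rank G-\rank H\geq2$. We determine the discrete subgroups of $G$ with reductive Zariski closure that act properly and cocompactly on $G/H$. Up to isogeny and compact factors they exist only for two spaces, $\SO(7)/\SO(5)$ and $\SO(8)/\SO(5)$, and they are virtually uniform lattices in $G_2$ and $\Spin(7)$. We also show that if $G$ has rank at least three, every torsion-free Zariski-dense discrete subgroup of $G\times G$ acting properly and cocompactly on $G$ is the graph of a bounded homomorphism on a uniform lattice.
\end{abstract}

\maketitle

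\section{Introduction}

Let $\kk$ be a finite extension of $\Q_p$, let $G$ be the group of $\kk$-points of a connected semisimple $\kk$-group, and let $H$ be that of a connected reductive subgroup. If a discrete subgroup $\Gamma$ of $G$ acts properly and cocompactly on $G/H$, then $\Gamma\backslash G/H$ is called a \emph{compact quotient} of $G/H$. It is \emph{standard} if $\Gamma$ is virtually a uniform lattice in an algebraic subgroup acting properly on $G/H$. The \emph{corank} of $G/H$ is $d=\rank_\kk G-\rank_\kk H$. The basic example is the group manifold $(G\times G)/\Delta_G$, that is, $G$ with the action of $G\times G$ by left and right multiplication. Its corank is the rank of $G$.

Over $\R$, compact quotients have been studied since the work of T.~Kobayashi \cite{ko89} and Y.~Benoist \cite{be96}. Kobayashi conjectured that $G/H$ has a compact quotient only if it has a standard one. Recently F.~Kassel and N.~Tholozan \cite{kt} proved that proper cocompact actions are sharp, and related them to Anosov representations in corank one. With Y.~Morita they found strong homotopical obstructions \cite{kmt}.

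Over a $p$-adic field the space $G/H$ is totally disconnected, and the topological arguments used over $\R$ are not available. Kassel \cite{ka08,ka10} described the compact quotients of group manifolds of rank one by finitely generated torsion-free groups, using the Bruhat--Tits tree. She showed that they are flexible and that $\Gamma$ can be Zariski-dense with both projections unbounded. She also proved that standard actions coming from a subgroup of rank one stay proper under deformation \cite{ka12}. In corank at least two, three questions arise:
\begin{enumerate}
\item which spaces $G/H$ have compact quotients?
\item are these quotients standard?
\item do the flexible Zariski-dense examples of \cite{ka10} have analogues for group manifolds of higher rank?
\end{enumerate}
We answer the first two questions for absolutely simple $G$ and quotients with \emph{reductive holonomy}, meaning that the Zariski closure of $\Gamma$ is reductive. We answer the third in rank at least three.

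\subsection{Statement of the main results}

When $H$ is compact, the compact quotients of $G/H$ come from the uniform lattices of $G$. Apart from this case there are only two examples.

\begin{theo}\label{main}
Assume that $G$ is absolutely almost simple, that $H$ is noncompact, and that $d\geq2$. Then $G/H$ has a compact quotient with reductive holonomy if and only if, up to isogeny,
$$G=\SO(q),\qquad H=\SO(F)\times H',$$
where $q$ is a split quadratic form of dimension $7$ or $8$, the subspace $F$ is nondegenerate of dimension $5$ and Witt index $1$, and $H'$ is a connected subgroup of the compact group $\SO(F^\perp)$.

Every such quotient is standard: $\Gamma$ is virtually a uniform lattice in a split group of type $G_2$ if $\dim q=7$, and in a split group $\Spin(7)$ if $\dim q=8$.
\end{theo}

The holonomy is automatically reductive unless a finite-index subgroup of $\Gamma$ lies in a proper parabolic subgroup. Over $\R$ one can always pass to the semisimplification of $\Gamma$, because cocompactness is detected by cohomological dimension. We do not know how to do this over $\kk$, and the existence of compact quotients with nonreductive holonomy remains open.

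For group manifolds the answer to question (3) is negative. From now on we regard $\kk$-groups as $\Q_p$-groups by restriction of scalars, and Zariski closures are taken over $\Q_p$ unless stated otherwise.

\begin{theo}\label{group}
Let $G$ be almost simple over $\Q_p$, of rank at least $3$. Let $\Gamma$ be a torsion-free Zariski-dense discrete subgroup of $G\times G$. Then $\Gamma$ acts properly and cocompactly on $(G\times G)/\Delta_G$ if and only if, after possibly exchanging the factors,
$$\Gamma=\{(\gamma,\omega(\gamma)),\ \gamma\in\Gamma_0\},$$
where $\Gamma_0$ is a uniform lattice of $G$ and $\omega:\Gamma_0\to G$ is a homomorphism with bounded image.
\end{theo}

\subsection{Strategy of the proof}

Both theorems come from the following statement, which holds for every semisimple $G$. The notation is recalled in Section~\ref{rappels}.

\begin{theo}\label{plane}
Let $\Gamma$ be a discrete subgroup of $G$ acting properly and cocompactly on $G/H$, of corank $d\geq1$. Assume that its Zariski closure $L$ is connected and reductive, with compact center. Let $\fa_L^+\subset\fa_L$ be a Weyl chamber of $L$, let $W_L$ be the Weyl group, and let $\cL\subset\fa_L^+$ be the limit cone of $\Gamma$. There is a $d$-dimensional subspace $E$ of $\fa_L$, contained in $W_L\cL$ and spanned by $E\cap\fa_L^+$, such that for every almost simple factor $L'$ of $L$ one of the following holds:
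\begin{enumerate}
\item[(a)] $E$ contains $\fa_{L'}$;
\item[(b)] each simple root of $L'$ which is not identically zero on $E$ is positive at every point of $E\cap\fa_L^+$ with nonzero component in $\fa_{L'}$.
\end{enumerate}
\end{theo}

Our substitute for cohomological dimension is the order of divergence of a Poincar\'e series. Comparing volumes in $G$, we show that cocompactness forces a critical Poincar\'e series of $\Gamma$ to diverge like $R^d$ (Proposition~\ref{volume}). We deduce that almost every flat, for a Bowen--Margulis--Sullivan measure on $\Gamma\backslash L$, returns to a compact set along a $d$-dimensional plane $E$. Recurrence along the walls of $E$ gives the measure a product structure. By Zariski density this makes it invariant under root groups, so $E$ is invariant under the corresponding reflections. Theorem~\ref{main} then follows from theorems of Luna and Onishchik on factorizations of reductive groups.

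The second half of this scheme is modelled on the work of M.~Fr\k aczyk and M.~Lee \cite{fl}. They classified the Zariski-dense discrete subgroups of real semisimple groups with a \emph{finite} Bowen--Margulis--Sullivan measure, by the high entropy method \cite{ek,el}, extending results of Kleiner--Leeb \cite{kl} and Quint \cite{qu05}. Our measure is in general infinite, and the returns follow $E$ only up to sublinear errors, so the usual product lemma does not apply. We replace it with a martingale argument in the spirit of Ledrappier's invariance principle \cite{le}. The idea of integrating over $H$ to constrain a compact quotient goes back to Margulis \cite{ma97}. Factorizations were used to classify real standard quotients by Boche\'nski and Tralle \cite{bt}.

\subsection{A complementary result}

The volume estimate also gives a higher rank version of the cocompactness criterion of \cite{ka10}, with no assumption on the holonomy.

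\begin{prop}\label{graph}
Let $G$ be almost simple over $\Q_p$, of rank at least $2$. Let $\Gamma_0$ be a discrete subgroup of $G$ and $\omega:\Gamma_0\to G$ a homomorphism. The graph of $\omega$ acts properly and cocompactly on $(G\times G)/\Delta_G$ if and only if $\Gamma_0$ is a uniform lattice and $\omega$ has bounded image.
\end{prop}

\subsection{Plan of the article}

Section~\ref{rappels} contains reminders. In Section~\ref{necessary} we prove sharpness and the divergence estimate. The plane $E$ is constructed in Section~\ref{recurrence} and the product structure in Section~\ref{product}. In Section~\ref{holonomy} we prove Theorem~\ref{plane}. The other results are deduced in Section~\ref{classification}.

\section{Notation and reminders}\label{rappels}

The letters $c,C$ denote positive constants which may change from line to line.

\subsection{Cartan projections}

Let $G$ be a connected semisimple $\Q_p$-group. Fix a maximal split torus, let $A$ be the group of values at $p$ of its cocharacters, and set $\fa=A\otimes\R$. We regard $A$ as a lattice in $\fa$, and normalize the roots so that $a\in A$ acts on $\fg_\beta$ by a scalar of absolute value $e^{\beta(a)}$. Let $W$ be the Weyl group, $|\cdot|$ a $W$-invariant Euclidean norm, $\fa^+$ a closed Weyl chamber and $\iota$ the opposition involution. We write $v^+$ for the point of $Wv\cap\fa^+$. Put $m_\beta=\dim\fg_\beta$ and $2\rho=\sum_{\beta>0}m_\beta\beta$.

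Let $K$ be a special maximal compact subgroup adapted to $A$, and $\mu:G\to\fa^+$ the Cartan projection. We have $\mu(g^{-1})=\iota\mu(g)$ and
\begin{equation}\label{triangle}
|\mu(g_1gg_2)-\mu(g)|\leq|\mu(g_1)|+|\mu(g_2)|,\qquad \vol(KgK)\asymp e^{2\rho(\mu(g))}.
\end{equation}
For $v\in\fa^+$ we choose $a_v\in A\cap\fa^+$ at bounded distance from $v$. Every $g$ lies in $Ka_{\mu(g)}\cC$ for a fixed compact set $\cC$.

We conjugate $H$ so that the chosen torus contains a maximal split torus of $H$. This gives a rational subspace $\fa_H\subset\fa$ of codimension $d$. Set $\delta_H(g)=\dist(\mu(g),W\fa_H)$. This function is bounded on $H$. A closed subgroup acts properly on $G/H$ if and only if $\delta_H$ is a proper function on it \cite{be96,ko96}.

Let $N^\pm$ be the unipotent radicals of two opposite standard parabolic subgroups. A compact open subgroup of $N^\pm$ is \emph{graded} if it is the exponential of a sum of lattices in the root spaces. There are arbitrarily small and arbitrarily large graded subgroups. If $a\in A$ is dominant, then $n\mapsto ana^{-1}$ maps each graded subgroup of $N^-$ into itself.

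\subsection{Zariski-dense discrete subgroups}\label{dense}

Let $\Gamma$ be an infinite Zariski-dense discrete subgroup of a semisimple group $L$. Its \emph{limit cone} $\cL$ is the asymptotic cone of $\mu(\Gamma)$. It is convex and $\iota$-invariant, and $\mu(\Gamma)$ stays at bounded distance from it \cite[\S4]{be97}. The \emph{growth indicator} is
$$\psi(v)=|v|\,\inf_{\mathcal O}\ \limsup_{R\to\infty}\frac1R\log\#\{\gamma\in\Gamma,\ \mu(\gamma)\in\mathcal O,\ |\mu(\gamma)|\leq R\},$$
where $\mathcal O$ runs over the open cones containing $v$. On $\cL$ it is finite, nonnegative, concave, upper semicontinuous and $\iota$-invariant \cite[Th.~4.2.2]{qu02a}.

Let $\theta$ be the set of simple roots that do not vanish identically on $\cL$. Let $\fa_\theta$ be the common kernel of the other simple roots, $\fa_\theta^+=\fa_\theta\cap\fa^+$ and $A_\theta=A\cap\fa_\theta$. Let $Z$ be the centralizer of $A_\theta$, and $P=ZN^+$ and $P^-=ZN^-$ the associated parabolic subgroups. A vector is \emph{regular} if all the roots of $\theta$ are positive on it. By convexity $\cL$ contains regular vectors. Linear forms on $\fa_\theta$ are extended to $\fa$ by orthogonal projection.

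For $g\in KzN^+$ with $z\in Z$, let $\sigma(g)\in\fa_\theta$ be the vector given by the absolute values of the characters of $Z$ at $z$. Define $\sigma^-$ in the same way with $N^-$, and set $\sigma(\gamma,gP)=\sigma(\gamma g)-\sigma(g)$. A probability measure $\nu$ on $L/P$ is \emph{$\varphi$-conformal}, for a linear form $\varphi$ on $\fa_\theta$, if
$$\nu(\gamma B)=\int_Be^{-\varphi(\sigma(\gamma,\xi))}\,d\nu(\xi)\qquad(\gamma\in\Gamma).$$
Its support is $\Gamma$-invariant, hence Zariski-dense.

If $\varphi\geq\psi$ on $\cL$, with equality at a regular vector $u$, then a $\varphi$-conformal measure exists \cite[Th.~8.4]{qu02b}. We recall the construction, which is the same over all local fields. Let $\ell=\sum_{\alpha\in\theta}\alpha$, assume $\ell(u)=1$, and put $b(v)=|v-\ell(v)u|^2/|v|$. Write $\gamma\in k_\gamma a_{\mu(\gamma)}\cC$ with $k_\gamma\in K$, and place at $k_\gamma P$ the mass $e^{-(\varphi+b+s\ell)(\mu(\gamma))}$, corrected by Patterson's slowly varying factor. As $s\downarrow0$, the normalized mass concentrates on elements for which $\mu(\gamma)$ goes to infinity in the direction $u$. For those, the $\fa_\theta$-component of $\mu(\gamma_0\gamma)-\mu(\gamma)$ is $\sigma(\gamma_0,k_\gamma P)+o(1)$. So every weak limit is $\varphi$-conformal.

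\section{A necessary condition for cocompactness}\label{necessary}

In this section $\Gamma$ is any discrete subgroup of $G$ acting properly and cocompactly on $G/H$. We write $G=\Gamma\cC H$, where $\cC$ is a finite union of cosets $gK$. Our aim is the following counting estimate.

\begin{prop}\label{volume}
There is a continuous, positively homogeneous, piecewise linear function $\Phi$ on $\fa^+$ such that
\begin{enumerate}
\item $\#\{\gamma\in\Gamma,\ |\mu(\gamma)-u|\leq1\}\leq Ce^{\Phi(u)}$ for all $u\in\fa^+$;
\item $\sum_{|\mu(\gamma)|\leq R}e^{-\Phi(\mu(\gamma))}\geq cR^d$ for all large $R$.
\end{enumerate}
\end{prop}

\subsection{Sharpness}

The next statement was proved over $\R$ by Kassel and Tholozan \cite{kt}. We include a short proof in our setting.

\begin{lem}\label{sharp}
The group $\Gamma$ is finitely generated, and $|\mu(\gamma)|\leq C\delta_H(\gamma)+C$ for all $\gamma\in\Gamma$.
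\end{lem}

\begin{proof}
Let $\gamma\in\Gamma$ and $0<R\leq\delta_H(\gamma)$. Write $\gamma=b_1ab_2$, with $b_1,b_2$ in a fixed compact set and $a\in A$ within bounded distance of $s+\tau$, where $s\in\fa_H$ and $|\tau|=\delta_H(\gamma)$. Choose $t\in A$ within bounded distance of $R\tau/|\tau|$, and write $b_2^{-1}t^{-1}=\gamma_1gh$ with $\gamma_1\in\Gamma$, $g\in\cC$ and $h\in H$. Then
$$\gamma_1=b_2^{-1}t^{-1}h^{-1}g^{-1},\qquad\gamma\gamma_1=b_1at^{-1}h^{-1}g^{-1}.$$
Moreover $at^{-1}$ is the product of an element of norm at most $\delta_H(\gamma)-R+C$ and an element of $H$. By \eqref{triangle} there is a constant $C_0$, independent of $\gamma$ and $R$, with
$$\delta_H(\gamma_1)\leq R+C_0,\qquad\delta_H(\gamma\gamma_1)\leq\delta_H(\gamma)-R+C_0.$$
Take $R=C_0+1$. By properness the set $\{\delta_H\leq2C_0+1\}$ is finite in $\Gamma$. By induction, $\gamma$ is a product of at most $\delta_H(\gamma)+1$ elements of this set and their inverses.
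\end{proof}

\subsection{Two estimates on $K$}

Set $f(g)=e^{-2\rho(\mu(g))}$. For $u,v\in\fa^+$ let
$$\varphi_0(u,v)=\sum_{\beta>0}m_\beta\max(\beta(u),\beta(v))=\rho(u)+\rho(v)+\rho\big((v-u)^+\big).$$

\begin{lem}\label{Kint}
For all $u,v\in\fa^+$:
\begin{enumerate}
\item $\int_Kf(a_u^{-1}ka_v)\,dk\leq Ce^{-\varphi_0(u,v)}$;
\item the set of $k\in K$ with $|\mu(a_u^{-1}ka_v)-(v-u)^+|\leq C$ has measure at least $c\exp\big(2\rho((v-u)^+)-\varphi_0(u,v)\big)$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume $u,v\in A$. In this proof $Z$, $N^\pm$ and $\sigma$ refer to a minimal parabolic subgroup.

(1) The function $t\mapsto e^{\rho(t)}\int_{N^-}f(nt)\,dn$ on $A$ is $W$-invariant, being a Satake transform. We have $f(nt)\leq e^{-2\rho(\sigma(n)+t)}$, and $e^{-2\rho(\sigma(n))}$ is integrable on $N^-$. Using this for dominant $t$, we get for all $t\in A$
\begin{equation}\label{abel}
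\int_{N^-}f(nt)\,dn\leq Ce^{-\rho(t)-\rho(t^+)}.
\end{equation}
The open sets $N^+ZN^-w$, $w\in W$, cover $G$. Hence $K$ is covered by the sets $N_0^+Z_0N_0^-w$, with $Z_0$ compact and $N_0^\pm$ graded. Since $a_u^{-1}N_0^+a_u\subset N_0^+$, it suffices to bound, for each $w$,
$$I_w=\int_{N_0^-}f(a_u^{-1}nb)\,dn,\qquad b=wa_vw^{-1}.$$
Up to a bounded factor, the integrand is right invariant under the group $B=bN_0^-b^{-1}$. The index of $B\cap N_0^-$ in $B$ is $e^{\rho(v)-\rho(wv)}$. Therefore, by a change of variables and \eqref{abel},
$$I_w\leq Ce^{\rho(wv)-\rho(v)}\int_{N^-}f(a_u^{-1}nb)\,dn\leq Ce^{-\rho(u)-\rho(v)-\rho((wv-u)^+)}.$$
Finally $\rho((wv-u)^+)\geq\rho((v-u)^+)$, because $v-u$ lies in the convex hull of the $W$-orbit of $wv-u$.

(2) Now take $N_0^\pm$ and $Z_0$ inside $K$, with $Z_0$ open in $Z$. Consider the elements $k=n^+zn^-$ with $n^+\in N_0^+$, $z\in Z_0$ and $n^-\in(a_uN_0^-a_u^{-1})(a_vN_0^-a_v^{-1})$. For them $a_u^{-1}ka_v$ differs from $a_u^{-1}a_v$ by bounded factors on both sides. Their measure is comparable to $\exp(-\sum_{\beta>0}m_\beta\min(\beta(u),\beta(v)))$, which is the stated quantity.
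\end{proof}

\subsection{Proof of Proposition~\ref{volume}}

For $s\in\fa_H$ let $2\rho_H(s)$ be the sum of $\max(\beta(s),0)$ over the roots $\beta$ of $H$, with multiplicities. Let $H(s)$ be the set of $h\in H$ whose Cartan projection in $H$ is within a fixed large distance of the Weyl orbit of $s$. Then $H(s)$ has Haar measure $\asymp e^{2\rho_H(s)}$, and $\mu=s^++O(1)$ on it. Define
$$\Phi(u)=\min_{s\in\fa_H}\big(\varphi_0(\iota u,s^+)-2\rho_H(s)\big).$$
The expression in parentheses is piecewise linear in $(u,s)$. It is nonnegative because $\varphi_0(\iota u,s^+)\geq2\rho(s^+)\geq2\rho_H(s)$. So the minimum is attained, and $\Phi$ is piecewise linear.

(1) By properness, $\sum_\gamma\int_H\mathbf 1_{\gamma Kh}(x)\,dh\leq C$ for all $x\in G$. Fix $u$ and $s$, and integrate over the set of $x$ such that $\mu(x)$ is within a large constant of $y=(s^+-\iota u)^+$. This set has volume $\asymp e^{2\rho(y)}$. By Lemma~\ref{Kint}(2), each pair $(\gamma,h)$ with $|\mu(\gamma)-u|\leq1$ and $h\in H(s)$ contributes at least $ce^{2\rho(y)-\varphi_0(\iota u,s^+)}$. So the number of such $\gamma$ is at most $Ce^{\varphi_0(\iota u,s^+)-2\rho_H(s)}$. Now minimize over $s$.

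(2) By cocompactness, $\sum_\gamma\int_H\mathbf 1_{\gamma\cC h}(x)\,dh\geq c$ for all $x\in G$. Multiply by $f(x)$ and integrate over $\{|\mu|\leq R\}$. By \eqref{triangle} the integral of $f$ over this set is $\asymp R^{\dim\fa}$. If $\gamma\cC h$ meets this set, then $\delta_H(\gamma)\leq R+C$, so $|\mu(\gamma)|$ and $|\mu(h)|$ are at most $CR$ by Lemma~\ref{sharp}. Lemma~\ref{Kint}(1) gives
$$cR^{\dim\fa}\leq\sum_{|\mu(\gamma)|\leq CR}\ \sum_{\substack{s\in A\cap\fa_H\\|s|\leq CR}}e^{2\rho_H(s)-\varphi_0(\iota\mu(\gamma),s^+)}\leq CR^{\dim\fa_H}\sum_{|\mu(\gamma)|\leq CR}e^{-\Phi(\mu(\gamma))}.$$
As $\dim\fa-\dim\fa_H=d$, this proves (2). \qed

\section{Recurrence along a plane of dimension $d$}\label{recurrence}

In Sections~\ref{recurrence} to~\ref{holonomy} we work under the assumptions of Theorem~\ref{plane}. We replace $L$ by its adjoint group, and $\Gamma$ by a torsion-free finite-index subgroup of its image, which exists by Lemma~\ref{sharp} and Selberg's lemma. The letters $\fa$, $A$, $W$, $K$, $\mu$ now refer to $L$, and we use the notation of \S\ref{dense}.

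We may assume that the chosen split torus of $L$ lies in that of $G$. The Cartan projection in $G$ of $g\in L$ is then within bounded distance of the dominant representative of $\mu(g)$. Section~\ref{necessary} thus provides two facts, and these are all we shall use.
\begin{enumerate}
\item[(A)] There is a linear map $\pi:\fa\to\R^d$, sending $A$ into $\Z^d$, such that $|v|\leq C|\pi(v)|$ on $W\cL$. It is the projection modulo $\fa_H$.
\item[(B)] There is a piecewise linear function $\Phi$ on $\fa^+$ with $\psi\leq\Phi$ on $\cL$ and $\sum_{|\mu(\gamma)|\leq R}e^{-\Phi(\mu(\gamma))}\geq cR^d$ for large $R$.
\end{enumerate}

\subsection{Conformal measures}

\begin{lem}\label{conformal}
There is a linear form $\varphi$ on $\fa_\theta$ such that $\varphi$ and $\varphi\circ\iota$ both admit conformal measures and
\begin{equation}\label{diverge}
\limsup_{R\to\infty}R^{-d}\sum_{|\mu(\gamma)|\leq R}e^{-\varphi(\mu(\gamma))}>0.
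\end{equation}
\end{lem}

\begin{proof}
Cut $\fa^+$ into finitely many closed polyhedral cones on which $\Phi$ is linear. Those that meet the relative interior of $\cL$ cover $\cL$. For such a cone $D$, separation of a concave function from a polyhedral convex one \cite[Th.~20.2 and 31.1]{ro} gives a linear form which is $\geq\psi$ on $\cL$ and $\leq\Phi$ on $D\cap\cL$. Since $\mu(\Gamma)$ is at bounded distance from $\cL$, one of these forms, say $\varphi_1$, satisfies \eqref{diverge}. For the same reason it is enough to find $\varphi\leq\varphi_1$ on $\cL$ admitting the required measures.

Let $\ell=\sum_{\alpha\in\theta}\alpha$ and $b=(\prod_{\alpha\in\theta}\alpha)^{1/\#\theta}$. For $\eps>0$ let $s_\eps$ be the maximum of $\psi-\varphi_1+\eps b$ on $\cL\cap\{\ell=1\}$, attained at $u_\eps$. At a nonregular point, $b$ has infinite slope toward any regular point of $\cL$, while the concave function $\psi$ has slope bounded below. So $u_\eps$ is regular. By concavity of $\psi$, the form
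$$\varphi_\eps=\varphi_1-\eps\,db_{u_\eps}+s_\eps\ell$$
is $\geq\psi$ on $\cL$, with equality at $u_\eps$. This remains true if we compose $\varphi_\eps$ with the orthogonal projection onto the span of $\cL$, and we do so. Then $\varphi_\eps$ and $\varphi_\eps\circ\iota$ have conformal measures by \S\ref{dense}.

On $\cL$ we have $0\leq\varphi_\eps\leq\varphi_1+s_\eps\ell$, and $\limsup_{\eps\to0}s_\eps\leq0$. So the forms $\varphi_\eps$ are bounded as $\eps\to0$, and we pass to a limit of the forms and of the measures.
\end{proof}

Let $\nu$ be $\varphi$-conformal. Identifying $L/P$ with $L/P^-$ by the longest element of $W$, we turn a $(\varphi\circ\iota)$-conformal measure into a measure $\nu^-$ on $L/P^-$. The space $L/Z$ is the set of pairs of opposite flags. With $dz$ a Haar measure on $Z$, the formula
$$dm(g)=e^{\varphi(\sigma(g)-\sigma^-(g))}\,d\nu(gP)\,d\nu^-(gP^-)\,dz$$
defines a Radon measure on $L$, left $\Gamma$-invariant and right $Z$-invariant. We also write $m$ for the induced measure on $\Omega=\Gamma\backslash L$. Its leafwise measures along $N=N^-$ are
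$$dm_g(n)=e^{\varphi(\sigma(gn))}\,d\nu(gnP).$$
They depend only on $\Gamma g$, and $m_{ga}$ is proportional to the image of $m_g$ under $n\mapsto a^{-1}na$ for $a\in A_\theta$. The leafwise measures $m_g^+$ along $N^+$ are defined in the same way from $\nu^-$. The formula for $m$ gives $m(gK)\leq Ce^{C|\mu(g)|}$, hence
\begin{equation}\label{balls}
m\{g\in L,\ |\mu(g)|\leq R\}\leq Ce^{CR}.
\end{equation}

Fix a small graded subgroup $N_0=\exp\mathfrak n_0$ of $N$, such that the groups $N_j=\exp(p^j\mathfrak n_0)$, $j\geq0$, are normal in $N_0$. Fix an exhaustion $(\Omega_i)$ of $\Omega$ by compact open right $N_0$-invariant sets.

\subsection{Returns to a compact set}

For $x\in\Omega$ and $B\subset\Omega$, put $\Ret_B(x)=\{a\in A_\theta,\ xa\in B\}$. If $B$ is relatively compact and $a,a'\in\Ret_B(x)$, then $(a-a')^+$ is within bounded distance of $\mu(\Gamma)$. By (A),
\begin{equation}\label{lipschitz}
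|a-a'|\leq C_B|\pi(a-a')|+C_B.
\end{equation}
In particular $\Ret_B(x)$ has $O(R^d)$ points in the ball of radius $R$, uniformly in $x\in B$. Call a subset of $A_\theta$ \emph{thick} if, for some $c>0$, it has at least $cR^d$ points in this ball for arbitrarily large $R$. Let $\mathcal R$ be the set of flags $gP$ such that $\Ret_B(\Gamma g)\cap\fa_\theta^+$ is thick for some compact set $B$. This condition depends only on $gP$, because $a^{-1}ba$ is bounded for fixed $b\in P$ and dominant $a$. The set $\mathcal R$ is $\Gamma$-invariant.

\begin{lem}
We have $\nu(\mathcal R)>0$.
\end{lem}

\begin{proof}
The supports of $\nu$ and $\nu^-$ are Zariski-dense. By compactness there is a compact set $\mathcal O$ of pairs of opposite flags all of whose slices $\{\xi,\ (\xi,\zeta)\in\mathcal O\}$ and $\{\zeta,\ (\xi,\zeta)\in\mathcal O\}$ have measure at least $c$.

Write $\gamma\in\Gamma$ as $b_1ab_2$, with $a=a(\gamma)\in A_\theta\cap\fa^+$ and $b_1,b_2$ bounded. The flags $\xi'$ with $(\xi',b_2^{-1}P^-)\in\mathcal O$ have the form $b_2^{-1}nP$, with $n\in N$ bounded. For them $\sigma(\gamma,\xi')=a+O(1)$. So the flags $\xi=\gamma\xi'=b_1(ana^{-1})P$ form a set of measure at least $ce^{-\varphi(a)}$. If $(\xi,\zeta)\in\mathcal O$, then $(\xi,\zeta)=(gP,gP^-)$ with $g=b_1(ana^{-1})n^+$ and $n^+\in N^+$ bounded. Both $g$ and
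$$\gamma^{-1}ga=b_2^{-1}n(a^{-1}n^+a)$$
are bounded. Hence, for a fixed compact set $\cC\subset L$, we have $m\{g\in\cC,\ ga\in\gamma\cC\}\geq ce^{-\varphi(a)}$.

Let $B$ be the image of $\cC$ in $\Omega$. Summing over $\gamma$ and using \eqref{diverge}, we find
$$\int_B\#\{a\in\Ret_B(x)\cap\fa_\theta^+,\ |a|\leq R\}\,dm(x)\geq cR^d$$
for arbitrarily large $R$. The integrand is $O(R^d)$, so the reverse Fatou lemma applies and gives the result.
\end{proof}

We replace $\nu$ by its normalized restriction to $\mathcal R$, which is still conformal, and change $m$ accordingly. Thus $m$-almost every $x$ has a thick set of dominant returns to some $\Omega_i$.

\subsection{The plane $E$}

Identify $\fa$ with the standard apartment of the Bruhat--Tits building of $L$, with origin $o$. For $g\in L$ let
$$T(g)=\{v\in\fa,\ \dist(g\cdot(tv),\Gamma o)=o(t)\text{ as }t\to+\infty\}.$$
The difference of two vectors of $T(g)$ lies in $W\cL$. So $T(g)\subset W\cL$, and $\pi$ is injective on $T(g)$ by (A). Put $r=\dim\fa_\theta$.

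\begin{prop}\label{slope}
There is a $d$-dimensional subspace $E\subset\fa_\theta$, spanned by $E\cap\fa_\theta^+$, with the following properties.
\begin{enumerate}
\item $T(g)=E$ for $m$-almost every $g$.
\item For every relatively compact Borel set $B$ and almost every $x\in B$, we have $\dist(a,E)=o(|a|)$ for $a\in\Ret_B(x)$, and $\dist(v,\Ret_B(x))=o(|v|)$ for $v\in E$.
\item There is an increasing sequence of $A_\theta$-invariant sets $Y_i$, with conull union, such that for $R\geq1$
$$m\{z\in Y_i,\ \Ret_{\Omega_i}(z)\text{ contains a point of norm}\leq R\}\leq C_iR^{r-d}.$$
\end{enumerate}
\end{prop}

\begin{proof}
Since thick return sets exist, $\pi(A_\theta)$ has rank $d$. We identify it with $\Z^d$ and write $A_\theta=S\oplus\Z^d$ and $a=(s(a),\pi(a))$, where $S\simeq\Z^{r-d}$. For $x\in\Omega_iA_\theta$ and $\tau\in\Z^d$ define, coordinate by coordinate,
$$h(x,\tau)=\inf_{a\in\Ret_{\Omega_i}(x)}\big(s(a)+C_i|\tau-\pi(a)|\big).$$
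If $C_i$ is large, \eqref{lipschitz} shows that $h$ is finite and Lipschitz in $\tau$, and that $h(x,\pi(a))=s(a)+O(1)$ for returns $a$. Moreover $h(xa,\tau)=h(x,\tau+\pi(a))-s(a)$. So $\{h(\cdot,0)\in[0,1)^{r-d}\}$ is a fundamental domain for $S$. We obtain a measure-preserving action of $\Z^d$ on the $\sigma$-finite space $\Omega_iA_\theta/S$, in which the image of $\Omega_i$ has finite measure.

By Wiener's ergodic theorem, the density $f_i(x)$ of $\pi(\Ret_{\Omega_i}(x))$ in $\Z^d$ exists almost everywhere and is an invariant integrable function on this space. Put $Y_i=\{f_i>1/i\}$. Then $Y_i/S$ has finite measure, and $\bigcup Y_i$ is conull by thickness. If $z$ has a return of norm at most $R$, then $|h(z,0)|\leq CR$. This proves (3).

On a finite measure space, a cocycle of $\Z^d$ bounded by $C|\tau|$ is almost everywhere equal to a linear function of $\tau$ plus $o(|\tau|)$ \cite{bd}. Apply this on $Y_i/S$ to $h(x,\tau)-h(x,0)$. We get a $d$-dimensional subspace $E(x)$, the graph of a linear map, which the returns follow up to sublinear error. Let $B\subset\Omega_i$, and apply the same result on $(Y_i\cap BA_\theta)/S$ to
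$$\dist(\tau,\pi\Ret_B(x))-\dist(0,\pi\Ret_B(x)).$$
The linear part is nonnegative in all directions, hence zero. This gives (2) with $E(x)$ in place of $E$. In particular $E(x)\subset T(x)$, and equality holds since $\pi$ is injective on $T(x)$.

The dominant returns are thick, so $E(x)\cap\fa_\theta^+$ spans $E(x)$. Now $T(g)\cap\fa_\theta^+$ depends only on $gP$, and $T(g)\cap(-\fa_\theta^+)$ depends only on $gP^-$. So, on almost all pairs of opposite flags, $E(g)$ is a function of the first flag and also a function of the second. Any two flags have a set of common opposites of positive $\nu^-$-measure. By Fubini's theorem $E(g)$ is almost everywhere constant.
\end{proof}

\section{Product structure along a wall}\label{product}

Fix a nonzero vector $\lambda\in E\cap\fa_\theta^+$. Write $N=VU$, where $V$ (resp.\ $U$) is generated by the root groups $U_{-\beta}\subset N$ with $\beta(\lambda)>0$ (resp.\ $\beta(\lambda)=0$). The group $U$ normalizes $V$. Put $V_j=V\cap N_j$ and $U_j=U\cap N_j$, so that $N_j=V_jU_j$. Write $N^+=V^+U^+$ in the same way. This section is devoted to the following result.

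\begin{prop}\label{prod}
For $m$-almost every $g$, the measure $m_g$ is a product measure in the coordinates $(v,u)\mapsto vu$ of $N$. The same holds for $m_g^+$ on $V^+U^+$.
\end{prop}

The two statements have the same proof, with $-\lambda$ in place of $\lambda$, so we treat the first. The idea is that over a time $n$ in the direction $\lambda$, the $U$-coordinate carries only $o(n)$ digits. It can therefore influence only $o(n)$ digits of the $V$-coordinate.

\subsection{A martingale estimate}

We measure distances between probability measures by $\|\pp-\qq\|=\sup_B|\pp(B)-\qq(B)|$.

\begin{lem}\label{hellinger}
Let $\pp\leq e^M\qq$ be two probability measures on a space. Let $\mathcal W$ be a finite family of subsets of positive $\pp$-measure, each equipped with a finite partition. Assume that
\begin{itemize}
\item if two distinct members meet, one is contained in a part of the other;
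\item on each member, the conditional laws of $\pp$ and $\qq$ on the set of parts are at distance more than $\delta$.
\end{itemize}
Then the set of points lying in at least $J$ members has $\pp$-measure at most $e^{M/2-\delta^2J/2}$.
\end{lem}

\begin{proof}
Complete $\mathcal W$ to a finite tree of successive subdivisions of the whole space, in which each member is subdivided into its parts. At each subdivision let $(\pp_i)$ and $(\qq_i)$ be the conditional laws, and let $\varkappa=\sum_i\sqrt{\pp_i\qq_i}$. We have $\varkappa\leq1$ always, and $\varkappa\leq e^{-\delta^2/2}$ at members of $\mathcal W$. The product of the factors $\varkappa^{-1}\sqrt{\qq_i/\pp_i}$ along the branch of a point has $\pp$-expectation $1$. The ratios $\qq_i/\pp_i$ multiply to at least $e^{-M}$. So this product is at least $e^{-M/2+\delta^2J/2}$ on the set in question.
\end{proof}

\subsection{Reduction to a counting estimate}

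Fix one of the sets $\Omega_i$, which we call $B$, an integer $j\geq1$, and $\delta>0$. For $y\in\Omega$ and a compact open subgroup $U'\subset U$, let $\pp(y,U')$ be the probability measure on the finite set $V_0/V_j$ given by
$$vV_j\longmapsto m_y(vV_jU')/m_y(V_0U').$$
We shall find $U'\subset U_j$ and $U''\supset U_0$ such that
\begin{equation}\label{goal}
\|\pp(y,U')-\pp(y,U'')\|\leq\delta\quad\text{for all $y\in B$ outside a set of measure }2\delta.
\end{equation}

This implies the proposition. Indeed, consider a cell $y_0N_0\subset B$ with its conditional measure, and coordinates $y=y_0vu$. After the obvious relabelling of $V_0/V_j$, the law $\pp(y,U')$ is the law of $vV_j$ given $uU'$. Under the same relabelling $\pp(y,U'')$ is constant on the cell. So the joint law of $(vV_j,uU_j)$ is, on average over the cells, within $O(\delta)$ of a product. Letting $\delta\to0$, and then varying $j$ and $B$, we see that $m_y|_{N_0}$ is a product for almost every $y$. By $A_\theta$-invariance the same holds on every $a^{-1}N_0a$, hence on $N$.

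By Egorov's theorem we can choose $i$ with $\Omega_i\supset B$, and a compact set $\cG\subset B\cap Y_i$ with $m(B\smallsetminus\cG)\leq\delta$, on which Proposition~\ref{slope}(2) holds uniformly for returns to $\Omega_i$. We write $\Ret=\Ret_{\Omega_i}$. We then take $\eps>0$ small, and $n$ large in terms of $\eps$. \emph{The constants below may depend on $j,\delta,i,\cG$, but not on $\eps$ or $n$.}

Let $e\in\fa_\theta$ satisfy $\alpha(e)=1$ for $\alpha\in\theta$. Let $c_0>0$ be such that all roots are bounded by $1$ on the ball of radius $c_0$. Set
$$\cB=\{a\in A_\theta,\ |a-t\lambda-2\eps ne|\leq c_0\eps n\text{ for some }t\in[n,2n]\}.$$
Then $\#\cB\asymp n(\eps n)^{r-1}$. On $\cB$ every root of $N^+$ is at least $\eps n$, and those of $U^+$ are at most $C\eps n$. We can therefore choose an integer $l\leq C\eps n$ such that for all $a\in\cB$
$$U'_a:=a^{-1}U_la\subset U_{j+\lceil\eps n\rceil},\qquad U''_a:=a^{-1}U_0a\supset U_0.$$
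Put $D(y,a)=\|\pp(y,U'_a)-\pp(y,U''_a)\|$ and
$$\chi(z)=\#\{a\in\cB,\ za\in\cG\text{ and }D(za,a)>\delta\}.$$

\begin{lem}\label{count}
We have $\chi(z)\leq C(\eps n)^d$ outside a set of $m$-measure at most $e^{-\eps n}$.
\end{lem}

Let us first deduce \eqref{goal}. The function $\chi$ vanishes outside $\cZ=\bigcup_{a\in\cB}\cG a^{-1}$. If $z=ya^{-1}$ with $y\in\cG$, then $\Ret(z)=\Ret(y)+a$. Since $-a$ is within $C\eps n$ of $E$, the point $z$ has a return of norm at most $C\eps n$. By Proposition~\ref{slope}(3) and \eqref{balls},
\begin{equation}\label{Zmeasure}
m(\cZ)\leq C(\eps n)^{r-d},\qquad m(\cZ N_0)\leq e^{C\eps n}.
\end{equation}
By invariance of $m$ and Lemma~\ref{count},
$$\sum_{a\in\cB}m\{y\in\cG,\ D(y,a)>\delta\}=\int_\cZ\chi\,dm\leq C(\eps n)^r+e^{-\eps n}\#\cB\leq C\eps\,\#\cB.$$
If $C\eps\leq\delta$, some $a\in\cB$ gives \eqref{goal}.

\subsection{Proof of Lemma~\ref{count}}

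Fix a cell $z_0N_0$ meeting $\cZ$, with its conditional probability measure and coordinates $z=z_0vu$. Let $\qq$ be the law of $v\in V_0$. Let $M>0$, to be chosen. The cosets of $U_l$ in $U_0$ of probability less than $e^{-M}$ have total probability at most $e^{C\eps n-M}$. Fix any other coset $uU_l$, and let $\pp$ be the conditional law of $v$ given this coset. Then $\pp\leq e^M\qq$.

For $a\in\cB$, an \emph{$a$-cell} is a left coset in $V_0$ of the group $u(aV_0a^{-1})u^{-1}$. Its \emph{parts} are the cosets of $u(aV_ja^{-1})u^{-1}$ that it contains. These groups depend only on $uU_l$. Let $z=z_0vu'$ with $u'\in uU_l$. Then $\pp(za,U'_a)$ and $\pp(za,U''_a)$ are the conditional laws of $\pp$ and $\qq$ on the parts of the $a$-cell of $v$. Call an $a$-cell \emph{marked} if it has positive $\pp$-measure, if these two laws are at distance more than $\delta$, and if $z_0v'u'a\in\cG$ for some $v'$ in the cell and some $u'\in uU_l$. Almost surely, $\chi(z)$ is at most the number of $a\in\cB$ for which the $a$-cell of $v$ is marked.

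Cover $\cB$ by at most $C(\eps n)^{d-1}$ \emph{tubes}. A tube is the preimage under $\pi$ of the $1$-neighborhood of a line parallel to $\pi(\lambda)$.

\smallskip\noindent
\emph{Claim. There is a constant $T$ such that, if $a,a'$ lie in the same tube and $|a-a'|\geq T$, then of a marked $a$-cell and a marked $a'$-cell which meet, one is contained in a part of the other.}
\smallskip

Put $b=a'-a$. Exchanging $a$ and $a'$ if necessary, we have $\pi(b)=-t\pi(\lambda)+O(1)$ with $0\leq t\leq Cn$. Let $v''$ be a common point of the two cells, and $y''=z_0v''ua$. Since the $a$-cell is marked, $y''\in yV_0U'_a$ for some $y\in\cG$. In particular $y''\in\Omega_i$, and likewise $y''b\in\Omega_i$. By \eqref{lipschitz}, $t$ is large if $T$ is large.

The point $y$ has a return $b_1=-t\lambda+o(t)$, uniformly in $y\in\cG$. For large $t$ we have $b_1^{-1}V_0b_1\subset V_0$. The roots of $U$ are $o(n)$ at $b_1$, so $b_1^{-1}U'_ab_1\subset U_0$ as well. Hence $y''b_1\in yb_1N_0\subset\Omega_i$. Both $b$ and $b_1$ are thus returns of $y''$, and \eqref{lipschitz} gives $b=-t\lambda+o(t)$. For large $T$ this implies $aV_0a^{-1}\subset a'V_ja'^{-1}$, which proves the claim.

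\smallskip
Color $A_\theta$ by the classes modulo a fixed finite-index subgroup with no nonzero element of norm less than $T$. By the claim, the marked cells with $a$ in a given tube and of a given color satisfy the assumptions of Lemma~\ref{hellinger}. So the conditional probability, in $z_0N_0$, that $\chi(z)$ exceeds $C(\eps n)^{d-1}J$ is at most
$$e^{C\eps n-M}+C(\eps n)^{d-1}e^{M/2-\delta^2J/2}.$$
Take $M$ to be a large multiple of $\eps n$, and $J$ a much larger multiple. Summing over the cells with the second bound of \eqref{Zmeasure}, we get an exceptional set of measure at most $e^{-\eps n}$. This proves Lemma~\ref{count} and Proposition~\ref{prod}. \qed

\section{Invariance under root groups}\label{holonomy}

We now combine the product structure with Zariski density.

\begin{prop}\label{coroot}
Let $\alpha$ be a simple root of an almost simple factor $L'$ of $L$, not identically zero on $E$. Assume that $\alpha(\lambda)=0$ for some $\lambda\in E\cap\fa^+$ with nonzero component in $\fa_{L'}$. Then the coroot $\alpha^\vee$ belongs to $E$.
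\end{prop}

We use the notation of Section~\ref{product} for this $\lambda$. Let $M$ be the Levi subgroup centralizing $\lambda$, and $Q=MV^+$. Let $F$ be the almost simple factor of $M$ containing the root groups $U_{\pm\alpha}$. Note that $\alpha\in\theta$, so $U_{-\alpha}\subset U$.

\subsection{Measures on the fibers of $L/P\to L/Q$}

Disintegrate $\nu=\int\nu_\eta\,d\bar\nu(\eta)$ over $L/Q$. For a Borel set $B\subset M$ which injects into $Q/P$, put
$$\kappa_g(B)=\int_Be^{\varphi(\sigma(gl))}\,d\nu_{gQ}(glP).$$
Then $\kappa_{gw}=\kappa_g$ for $w\in V^+$, and $\kappa_{gl}(B)=\kappa_g(lB)$ for $l\in M$. Moreover $dm_g(vu)=d\kappa_{gv}(u)\,d\bar\nu(gvQ)$. By Proposition~\ref{prod}, for $m$-almost every $g$ we have $\kappa_g(U_0)>0$ and
\begin{equation}\label{fibers}
\kappa_{gv}|_U=c_g(v)\,\kappa_g|_U\quad\text{for $\bar\nu$-almost every }gvQ,\ v\in V,
\end{equation}
with $c_g(v)\geq0$. The $V$-factor of $m_g$ is $c_g\bar\nu$. Let $\Sigma\subset V$ be its support, and let $\Sigma^+\subset V^+$ be the support of the $V^+$-factor of $m_g^+$.

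\begin{lem}\label{germ}
For almost every $g$, every neighborhood of $1$ meets $\Sigma$ (resp.\ $\Sigma^+$) in a Zariski-dense subset of $V$ (resp.\ $V^+$).
\end{lem}

\begin{proof}
Suppose that a nonzero polynomial $\Pi$ on $V$ vanishes on $\Sigma$ near $1$. By Proposition~\ref{slope}(2) there are $a_n\in A_\theta$, going to infinity in the direction $\lambda$, and $\gamma_n\in\Gamma$ such that $\gamma_n^{-1}ga_n$ converges to some $g_\infty$. After normalization and extraction, the polynomials $v\mapsto\Pi(a_nva_n^{-1})$, which have bounded degree, converge to a nonzero polynomial. Conjugation by $a_n$ contracts $V$. So this limit vanishes at $v$ whenever $g_\infty vuP$ is in the support of $\nu$. This contradicts the Zariski density of the support. The proof for $\Sigma^+$ is symmetric.
\end{proof}

\subsection{Holonomy}

Let $O=U_0P/P$, a compact open subset of $Q/P$. We view $\kappa_g|_{U_0}$ as a measure on $O$. Choose a compact open subgroup $M_0$ of $M$ preserving $O$. We take it so small that, whenever $l\in M_0$ and $lu\in u'P$ with $u,u'\in U_0$, we have $\sigma(u'^{-1}lu)=0$. Then $\kappa_{gl}|_O$ is the translate of $\kappa_g|_O$ by $l^{-1}$. Let $J$ be the stabilizer of $\kappa_g|_O$ in $M_0$. It is a compact $p$-adic Lie group.

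\begin{lem}\label{open}
For almost every $g$, the group $J$ contains an open subgroup of $F$.
\end{lem}

\begin{proof}
For $v^+\in V^+$ and $v\in V$ near $1$, write
$$(v^+)^{-1}v=v''\,l^{-1}w,\qquad v''\in V,\quad l=l(v^+,v)\in M_0,\quad w\in V^+.$$
For $m_g^+$-almost every $v^+u^+$ near $1$, the point $gv^+u^+$ satisfies \eqref{fibers}. We have $\kappa_{gv^+}=\kappa_g$, and $u^+\in M_0$ preserves $O$ and normalizes $V$. It follows that $\kappa_{gv^+v''}|_O$ is a multiple of $\kappa_g|_O$ for $\bar\nu$-almost every flag $gv^+v''Q=gvQ$.

On the other hand $gv^+v''=gvw^{-1}l$, so $\kappa_{gv^+v''}=\kappa_{gv}(l\,\cdot)$. By \eqref{fibers} at $g$, this equals $c_g(v)\kappa_g(l\,\cdot)$ on $O$. When $c_g(v)>0$, the element $l$ thus preserves $\kappa_g|_O$ up to a scalar, and the scalar is $1$ by comparing total masses. Since $J$ is closed, $l(v^+,v)\in J$ for all $(v^+,v)\in\Sigma^+\times\Sigma$ near $(1,1)$.

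By Lemma~\ref{germ}, the Zariski closure of $J$ contains all the values of the rational map $l$ over $\overline{\Q}_p$. These generate a connected normal subgroup of $M$. Differentiating twice at $(1,1)$, we see that its Lie algebra contains the span $\mathfrak i$ of the $\operatorname{Lie}(M)$-components of the brackets $[X^+,X]$, for $X^+\in\operatorname{Lie}V^+$ and $X\in\operatorname{Lie}V$. The space $\operatorname{Lie}V\oplus\mathfrak i\oplus\operatorname{Lie}V^+$ is an ideal of $\operatorname{Lie}L$. It meets $\operatorname{Lie}L'$ nontrivially, by the assumption on $\lambda$, hence contains it. So the Zariski closure of $J$ contains $F$.

Consequently $J$ has infinite image in the adjoint group of $F$, and $\operatorname{Lie}J$ has nonzero projection to the simple ideal $\operatorname{Lie}F$. It is also stable under $F$. Hence it contains $\operatorname{Lie}F$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{coroot}]
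By Lemma~\ref{open}, $\kappa_g|_{U_0}$ is left invariant under $F\cap U_j$ for some $j$. This subgroup is normal in $U_0$, so the measure is also right invariant under it. Hence $m_g|_{N_0}$ is right invariant under $U_{-\alpha}\cap N_j$. So for almost every $x$, the leafwise measure $m_x^\alpha$ of $m$ along $U_{-\alpha}$ is a Haar measure on $U_{-\alpha}\cap N_{j(x)}$, for some integer $j(x)$.

Apply Proposition~\ref{slope}(2) to $B=\{x\in\Omega_i,\ j(x)\leq i\}$. Since $\alpha$ is nonzero on $E$, almost every $x\in B$ has returns $a$ to $B$ with $\alpha(a)\to-\infty$. For these, $m_x^\alpha$ is a Haar measure on $a(U_{-\alpha}\cap N_i)a^{-1}$, and these groups exhaust $U_{-\alpha}$. So almost all leafwise measures are Haar measures, and $m$ is $U_{-\alpha}$-invariant (see \cite[\S6]{el}). Symmetrically, $m$ is $U_\alpha$-invariant.

The group generated by $U_{\pm\alpha}$ contains a representative $n_\alpha$ of the reflection $s_\alpha$, and $T(gn_\alpha)=s_\alpha T(g)$. By Proposition~\ref{slope}(1), $s_\alpha E=E$. As $\alpha$ is nonzero on $E$, we get $\alpha^\vee\in E$.
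\end{proof}

\subsection{Proof of Theorem~\ref{plane}}

Take $E$ from Proposition~\ref{slope}. It lies in $W\cL$ because $E=T(g)$ for some $g$. Let $L'$ be a factor for which (b) fails, and let $I$ be the set of its simple roots whose coroot lies in $E$. By Proposition~\ref{coroot}, $I$ is nonempty. Choose $v$ in the span of the coroots of $I$, with positive coefficients and with $\alpha(v)>0$ for all $\alpha\in I$. Then $v\in E$. Choose also $\lambda_0\in E\cap\fa^+$ on which the roots of $I$ are positive.

Suppose that $I$ is not the whole Dynkin diagram of $L'$. The simple roots negative on $v$ are then the neighbors of $I$, and there is at least one. So the ray $\lambda_0+\R_+v$ leaves $\fa^+$ at a point $\lambda$ where a neighbor $\beta\notin I$ vanishes. The roots of $I$ are positive at $\lambda$, and $\beta(v)\neq0$. Proposition~\ref{coroot} gives $\beta\in I$, a contradiction. Hence (a) holds. \qed

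\section{Classification of compact quotients}\label{classification}

We return to the notation of the introduction. Theorem~\ref{plane} has the following consequence.

\begin{coro}\label{simple}
In Theorem~\ref{plane}, assume that $d\geq2$ and that $L$ has a single almost simple factor. Then $L$ has rank $d$ and acts properly on $G/H$, and $\Gamma$ is a uniform lattice in $L$.
\end{coro}

\begin{proof}
The cone $E\cap\fa_L^+$ has dimension at least $2$ and contains no line. So it has a nonzero boundary point, at which a simple root that is nonzero on $E$ vanishes. Thus (b) fails, $E=\fa_L$, and $\cL=\fa_L^+$. By Lemma~\ref{sharp}, $\fa_L$ meets the Weyl translates of $\fa_H$ only at $0$, so $L$ acts properly. Its orbits are closed with compact stabilizers, and $\Gamma$ is cocompact on each of them.
\end{proof}

\subsection{Group manifolds}

\begin{proof}[Proof of Proposition~\ref{graph}]
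The condition is sufficient, since bounded right translations affect neither properness nor cocompactness. Conversely, write $G=\bigcup_{\gamma\in\Gamma_0}\gamma\,\cC\,\omega(\gamma)^{-1}$ with $\cC$ compact. The function $f$ of Section~\ref{necessary} is not integrable on $G$, and $\varphi_0(u,v)\geq2\rho(u)$. So Lemma~\ref{Kint}(1) gives
$$\sum_{\gamma\in\Gamma_0}e^{-2\rho(\mu(\gamma))}=\infty.$$
Let $\phi\in L^2(\Gamma_0\backslash G)$ be the indicator function of $\Gamma_0K$. By \eqref{triangle}, this series is comparable to the sum of the matrix coefficients $\langle g\phi,\phi\rangle$ over representatives $g$ of $K\backslash G/K$. Let $G^+$ be the finite-index subgroup of $G$ generated by unipotent elements. If there were no nonzero $G^+$-invariant vector, these coefficients would decay exponentially in $|\mu(g)|$, because the rank is at least two \cite{oh}. The sum would then converge. Hence $\Gamma_0\backslash G$ has finite volume, and $\Gamma_0$ is a lattice. Like every lattice in a $p$-adic group, it is uniform.

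Suppose that $\omega$ is unbounded. The Zariski closure of its image is semisimple, and by superrigidity $\omega$ virtually induces a nontrivial algebraic homomorphism from $G$ to one of its adjoint factors \cite[Th.~IX.6.15 and VII.5.6]{ma91}. For dimension reasons, $\omega$ is then virtually induced by an automorphism of the adjoint group of $G$. The Cartan projection of the graph therefore comes boundedly close to all vectors $(u,u)$ with $u\in\fa^+$ fixed by the diagram automorphisms. This contradicts properness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{group}]
Only the necessity remains to be proved. Apply Theorem~\ref{plane} with $L=G\times G$ and $d=\rank G\geq3$. The cone $E\cap(\fa^+\times\fa^+)$ contains no line, so it has at least $d$ facets. If both factors satisfied (b), then on each facet one of the two components would vanish without vanishing on all of $E$. There would be at most two facets.

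So, after exchanging the factors, $E=\fa\times\{0\}$, and the limit cone contains $\fa^+\times\{0\}$. Suppose that infinitely many elements of $\Gamma$ had their first component in a compact set. Then the limit cone would contain a vector $(0,v)\neq0$, and by convexity also $(v,v)$. This contradicts Lemma~\ref{sharp}. Since $\Gamma$ is torsion-free, it is therefore a graph over a discrete subgroup of the first factor, and Proposition~\ref{graph} applies.
\end{proof}

\subsection{Factorizations}

We use two classical theorems over algebraically closed fields of characteristic zero. By Luna \cite{lu}, if $L$ and $H$ are reductive subgroups of a reductive group, then the generic double coset $LgH$ is closed. By Onishchik \cite{on} (see also \cite[Prop.~2.5]{kkps}), the decompositions $\fg=\fh_1+\fh_2$ of a simple Lie algebra into proper reductive subalgebras are the following, up to order and automorphisms. Here $\mathfrak z$ is abelian of dimension at most $1$, and $\mathfrak f$ is a reductive subalgebra of $\mathfrak{sl}_2$.
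$$\begin{array}{c|c|c|c|c|c}
&\fg&\fh_1&\fh_2&\fh_1\cap\fh_2&\\\hline
1&\mathfrak{sl}_{2n}&\mathfrak{sl}_{2n-1}+\mathfrak z&\mathfrak{sp}_{2n}&\mathfrak{sp}_{2n-2}+\mathfrak z&n\geq2\\
2&\mathfrak{so}_{2n}&\mathfrak{so}_{2n-1}&\mathfrak{sl}_n+\mathfrak z&\mathfrak{sl}_{n-1}+\mathfrak z&n\geq4\\
3&\mathfrak{so}_{4n}&\mathfrak{so}_{4n-1}&\mathfrak{sp}_{2n}+\mathfrak f&\mathfrak{sp}_{2n-2}+\mathfrak f&n\geq2\\
4&\mathfrak{so}_8&\mathfrak{so}_7&\mathfrak{spin}_7&\fg_2&\\
5&\mathfrak{so}_{16}&\mathfrak{so}_{15}&\mathfrak{spin}_9&\mathfrak{spin}_7&\\
6&\mathfrak{so}_7&\fg_2&\mathfrak{so}_6&\mathfrak{sl}_3&\\
7&\mathfrak{so}_7&\fg_2&\mathfrak{so}_5+\mathfrak z&\mathfrak{sl}_2+\mathfrak z&
\end{array}$$

Over $\kk$, an anisotropic absolutely simple group is an inner form of type $A$ \cite[Th.~6.5]{pr}. We also note the following.
\begin{enumerate}
\item[($*$)] If a $\kk$-subgroup of $G$ is of type $\fh_1$ in one of the rows 2 to 7, then its corank is at most $1$, and the vector representation of $G$ in that row is defined over $\kk$.
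\end{enumerate}
In rows 2 to 5, the vector representation is the only one of its dimension in which the subgroup fixes a line, and this line is unique. So the representation descends to $\kk$, and the subgroup is the orthogonal group of a hyperplane, up to isogeny. In rows 6 and 7, $G$ is an odd orthogonal group up to isogeny, and every $\kk$-form of $G_2$ is split.

\subsection{Proof of Theorem~\ref{main}}

Let $\Gamma$ define a compact quotient with reductive holonomy. After passing to a finite-index subgroup, its Zariski closures $L$ over $\Q_p$ and $L_\kk$ over $\kk$ are connected and reductive.

\smallskip\noindent\emph{Step 1: $\fl+\fh=\fg$.}
A regular function on the $\Q_p$-group $G$ which is invariant under $L\times H$ is bounded on $G=\Gamma\cC H$. It is thus constant on the cosets of unipotent one-parameter subgroups, hence constant. So $L\times H$ has a single Zariski-closed orbit. By Luna's theorem this orbit is dense, hence is everything. This gives $\fl+\fh=\fg$, and therefore $\fl_\kk+\fh=\fg$.

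\smallskip\noindent\emph{Step 2: $L$ acts properly.}
If $L_\kk\neq G$, then the pair $(\fl_\kk,\fh)$ appears in the table. By ($*$) and $d\geq2$, either we are in row 1, or $\fl_\kk=\fh_1$ and the row is not row 4. In all cases $L_\kk$ has a single almost simple factor $L_\kk'$.

The center of $L_\kk$ is compact. Otherwise we are in row 1, and $L_\kk$ is a Levi subgroup of type $(2n-1,1)$. Then $G$ is isogenous to $\SL_{2n}(\kk)$ and $H$ to $\mathrm{Sp}_{2n}(\kk)$. By \cite[Th.~3.3]{be96}, $\Gamma$ is virtually abelian, which is absurd.

The reductive algebra $\fl$ spans $\fl_\kk$ over $\kk$. So its center is contained in that of $\fl_\kk$, and it has a single simple ideal $\fl'$. This ideal is a form of $\fl_\kk'$ over a subfield $\kk_0\subset\kk$. By Corollary~\ref{simple}, $L$ acts properly, has rank $d$, and contains $\Gamma$ as a uniform lattice.

\smallskip\noindent\emph{Step 3: $\kk_0=\kk$.}
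Let $\fh'$ be the projection of $\fl_\kk\cap\fh$ to $\fl_\kk'$. It is a proper reductive subalgebra, and $\fl'+\fh'=\fl_\kk'$ by Step 1. Suppose that $\kk_0\neq\kk$, and let $\tau_1\neq\tau_2$ be two $\kk_0$-embeddings of $\kk$ in $\bar\kk$. The simple algebra $\fl'\otimes_{\kk_0}\bar\kk$ surjects onto the direct sum of its quotients by $\fh'\otimes_{\tau_1}\bar\kk$ and $\fh'\otimes_{\tau_2}\bar\kk$. So it is the sum of these two subalgebras, which have the same type. This happens only in row 4. No proper subalgebra in the table has type $D_4$, so $L_\kk=G$ and $H$ has type $B_3$. This contradicts ($*$).

\smallskip\noindent\emph{Step 4: the remaining cases.}
Now $L_\kk'$ acts properly, so $L_\kk'\cap H$ is anisotropic. As $H$ is noncompact, $L_\kk\neq G$. The simple factors of $\fl_\kk\cap\fh$ are anisotropic, hence inner forms of type $A$. Also $\rank G\geq3$.

Row 5 is excluded, and so are rows 1 and 3 with $n\geq3$. In row 1 with $n=2$, the group $G$ is split and $H$ contains $\SL_3(\kk)$ or $\mathrm{Sp}_4(\kk)$ up to isogeny, so $d\leq1$.

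In rows 2 and 6, the intersection contains an inner form of $\SL_s$ with $s\geq3$. It acts on the vector representation, which is defined over $\kk$, as the sum of its standard representation, the dual one and a trivial one. The standard representation is not self-dual and is fixed by the Galois action, so it is defined over $\kk$. The form is then split, a contradiction.

In row 7, $G$ is split of rank $3$ and $L$ is the split group $G_2$. So $d=2$ and $\rank H=1$.

In row 3 with $n=2$, the subgroup $L$ fixes a vector in exactly one of the three $8$-dimensional representations. The factor of type $C_2$ of $H$ fixes a vector in exactly one of them too, and it is a different one. So $G$ is an inner form of $D_4$. Having rank at least $3$, it is split. By ($*$), $L$ has rank $3$. So $L$ is a split $\Spin(7)$, $d=3$ and $\rank H=1$.

In these last two cases the factor of type $B_2=C_2$ of $H$ is, up to isogeny, the orthogonal group of a $5$-dimensional subspace $F$ of a split quadratic space. Such an $F$ is isotropic, so its Witt index is $1$. Then $F^\perp$ is anisotropic. Indeed, in dimension $8$ it is isometric to the opposite of the anisotropic kernel of $F$. In dimension $7$, a hyperbolic $F^\perp$ would give total index $2$. So $G$, $H$ and $\Gamma$ are as stated.

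\smallskip\noindent\emph{Step 5: existence.}
Let $(G,H)$ be one of these pairs, and let $L$ be the split subgroup $G_2$, resp.\ $\Spin(7)$ acting by its spin representation. In the usual coordinates $\fa_H$ is a coordinate axis. Up to the Weyl group, $\fa_L$ is the hyperplane $x_1=x_2+x_3$, resp.\ $x_1=x_2+x_3+x_4$, which contains no coordinate axis. So $L$ acts properly on $G/H$. By the table, $L$ is transitive on $G/H$ over $\bar\kk$. It therefore has finitely many orbits on the $\kk$-points \cite[\S6.4]{pr}. A uniform lattice of $L$, which exists by \cite{bh}, acts properly and cocompactly on $G/H$ and has Zariski closure $L$. \qed

\end{document}
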